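# Polynomial Inapproximability of Temporal Reachability: Limiting vs. Preserving

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how well the cheapest modification of a temporal graph can be approximated. We consider two goals: (1) limiting the number of vertices that any one vertex reaches, by deleting or delaying connections, and (2) keeping the graph temporally connected at minimum cost. We show that there is an $\varepsilon>0$ such that, on $N$-vertex instances, the first goal has no polynomial-time $N^\varepsilon$-approximation unless FPT = W[1], and the second has none unless P = NP. The same bounds hold, respectively, for Directed Multicut and Directed Steiner Forest on acyclic digraphs. Polynomial-factor hardness for these two problems was previously derived from forms of the Sliding Scale Conjecture. Our reductions are deterministic and do not use the PCP theorem.

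## 1 Introduction

In a temporal graph each edge is available only at certain times, and a path must use its edges in chronological order [20]. The vertices reachable from $v$ are those that an infection or a message starting at $v$ can affect. An epidemiologist wants these sets to be small, whereas the operator of a communication network wants them to stay large.

Molter, Renken, and Zschoche [22] compared deleting and delaying as means of containing an outbreak with known sources. They determined the parameterized complexity of both operations with respect to the number of reached vertices, and proposed approximation as a direction for further work. We study approximability when the source is not known in advance. This is the original setting of Enright, Meeks, Mertzios, and Zamaraev [16].

> **MinMaxReachDelete**
> **Input:** A temporal graph $\mathcal G$ and an integer $r$.
> **Task:** Delete as few time-edges as possible so that every vertex reaches at most $r$ vertices.

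In **MinMaxReachDelay**, the chosen time-edges are instead postponed by $\delta$ time steps. Enright et al. gave an $r$-approximation for deleting and showed that constant factors are unlikely to be achievable. Deligkas and Potapov [11] proved NP-hardness for delaying.

The opposite goal goes back to Kempe, Kleinberg, and Kumar [20].

> **Minimum Temporal Connectivity**
> **Input:** A temporal graph with nonnegative weights on its time-edges, in which every vertex reaches every other.
> **Task:** Keep a set of time-edges of minimum weight that preserves this property.

Axiotis and Fotakis [2] gave a polynomial-factor approximation and showed quasi-NP-hardness within $2^{\log^{1-\gamma}N}$ for every $\gamma>0$.

Both goals thus leave open whether a ratio of $N^{o(1)}$ is possible. The same question is long-standing for their static relatives.

- **Directed Multicut** asks for a cheapest arc set separating given vertex pairs. It has an $N^{1/3+o(1)}$-approximation [7]. Chuzhoy and Khanna [9] proved hardness within $2^{\log^{1-\gamma}N}$, and within a polynomial factor under the Sliding Scale Conjecture [4, 12].
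- **Directed Steiner Forest** asks for a cheapest arc set connecting given pairs. It has an $N^{2/3+\gamma}$-approximation [5] and inherits hardness within $2^{\log^{1-\gamma}N}$ from Label Cover [15]. The Exponential Time Hypothesis gives a factor polynomial in the number of pairs, but not in the size of the graph [13].

**Our contribution.** We rule out subpolynomial ratios for all of these problems. For limiting reachability and for Directed Multicut we assume FPT ≠ W[1], which follows from the Exponential Time Hypothesis (Theorem 4). For preserving reachability and for Directed Steiner Forest we assume only P ≠ NP (Theorem 8).

We also obtain polynomial hardness for Minimum Monotone Satisfying Assignment: for weighted constant-depth formulas under FPT ≠ W[1], and for monotone circuits under P ≠ NP. Earlier work gave almost-polynomial NP-hardness [14] and polynomial hardness under average-case conjectures [8]; see [17] for the parameterized problem. Similarly, we raise the hardness of Minimum Label Path from almost-polynomial [18] to polynomial.

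Several ingredients have precedents. Lin [21] created gaps directly from Clique. Describing a witness by a histogram and a permutation is an idea of Cygan et al. [10], and we combine it with self-correction [6]. Tracking the few polynomials that agree often with a table is standard in low-degree testing [1]. Graphs of polynomials also underlie a recent PCP-free hardness proof for the closest vector problem [23]. Forcing paths onto lines by convexity goes back to Behrend [3] and Hesse [19], and our last step towards Directed Multicut adapts the approach of Chuzhoy and Khanna [9]. The main new parts are the two gap constructions (Lemmas 5 and 9) and the removal of labels in Lemma 11.

## 2 Preliminaries

We write $[n]=\{1,\dots,n\}$. The restriction of a vector $x$ to a coordinate set $T$, listed in increasing order, is $x|_T$. The *density* of a subset of a finite set is its relative size.

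**Complexity assumptions.** Clique asks whether a graph contains $k$ pairwise adjacent vertices. An algorithm running in time $f(k)$ times a polynomial in the input size, with $f$ computable, would imply FPT = W[1]. Exact Cover asks whether some members of a given set family partition the universe. It is NP-complete.

**Temporal graphs.** A temporal graph consists of vertices and *time-edges* $(\{u,v\},t)$, where $t$ is a positive integer. A *temporal path* is a path whose time-edges have strictly increasing times. A vertex *reaches* the ends of all temporal paths starting at it, including itself. *Delaying* a time-edge by $\delta$ replaces its time $t$ by $t+\delta$.

**Networks.** A digraph is *layered* if its vertices are partitioned into a sequence of layers and every arc leads from one layer to the next. A *network* $\mathcal N$ is a layered digraph with pairs $(s_j,z_j)$, where $s_j$ lies in the first layer and $z_j$ in the last. Some vertices in the inner layers are *priced* and have positive integer weights. The *size* of $\mathcal N$ is the number of vertices and pairs plus the total weight. We consider two optima:

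- $\operatorname{cut}(\mathcal N)$ is the least weight of a set of priced vertices that meets every $s_j$–$z_j$ path, for all $j$.
- $\operatorname{con}(\mathcal N)$ is the least weight of a set $S$ of priced vertices such that every pair is joined by a path whose priced vertices all lie in $S$.

By adding a new first and last layer, we may assume that all terminals are distinct. Splitting each priced vertex into an arc turns the two problems into special cases of Directed Multicut and Directed Steiner Forest. The remaining arcs get a prohibitive cost in the first case and cost zero in the second.

**Preliminary observations.** Both optima can be expressed in temporal graphs.

**Lemma 1.** *Given a network $\mathcal N$ with finite $\operatorname{cut}(\mathcal N)$, one can construct in polynomial time an instance $(\mathcal G,r)$ whose optimum is $\operatorname{cut}(\mathcal N)$, both for MinMaxReachDelete and for MinMaxReachDelay with any $\delta\ge1$.*

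*Proof.* Let $W$ be the total weight and $q$ the number of pairs. A *bundle* of width $m$ consists of $m$ internally disjoint paths of length two with common ends.

Replace each vertex $v$ by a bundle from $v^-$ to $v^+$. Its width is the weight of $v$ if $v$ is priced, and $W+1$ otherwise. Replace each arc $(u,v)$ by a bundle of width $W+1$ from $u^+$ to $v^-$. Number the resulting layers $1,\dots,\ell$, and give the edges between layers $i$ and $i+1$ time $i+1$.

For all $j\ne j'$, add a *shortcut* bundle of width $W+1$ from $s_j^-$ to $z_{j'}^+$, with times $\ell+1$ and $\ell+2$. Let $n_0$ be the number of vertices so far and put $B=n_0+W+1$. Attach $B$ *early leaves* to each $s_j^-$ at time $1$, and $B$ *late leaves* to each $z_j^+$ at time $\ell+3$. Set $r=n_0+qB$.

($\le$) Given a separating set, delete or delay the first edge of every path in the bundles of its vertices. The number of modified edges is the weight of the set.

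Consider a temporal path from $s_j^-$. If it starts with a shortcut, it can visit only the shortcut's midpoint, some $z_{j'}^+$ with $j'\neq j$, and a leaf. If it enters the layered part, the times force it to move forward. After a delayed edge it is stuck at a midpoint. From the last layer it can proceed only to a leaf or a shortcut midpoint.

Hence $s_j^-$ does not reach $z_j^+$, and it reaches at most $n_0+B+(q-1)B=r$ vertices. Its early leaves reach no more than it does. All remaining vertices reach no early leaf, and therefore at most $r$ vertices.

($\ge$) Let $X$ be a solution for either problem. As $\operatorname{cut}(\mathcal N)\le W$, we may assume $|X|\le W$. Let $S$ consist of the priced vertices all of whose bundle paths meet $X$. Its weight is at most $|X|$. If $S$ did not separate pair $j$, then $s_j^-$ would reach all $z_{j'}^+$, including $z_j^+$, through unmodified edges. It would thus reach at least $(q+1)B-W>r$ leaves. ∎

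**Lemma 2.** *Given a network $\mathcal N$ with finite $\operatorname{con}(\mathcal N)$, one can construct in polynomial time an instance of Minimum Temporal Connectivity with optimum $\operatorname{con}(\mathcal N)$.*

*Proof.* Split every vertex $v$ into an edge $\{v^-,v^+\}$, which carries the weight of $v$ if $v$ is priced. All other edges, including those added below, have weight zero. Number the layers $1,\dots,\ell$ and give the edges between layers $i$ and $i+1$ time $i+2$.

Add a vertex $o$. Join it at time $1$ to every vertex except the $s_j^-$, and at time $2$ to every vertex. At time $\ell+2$, join each $s_j^-$ to all other vertices except $z_j^+$.

The added edges connect every ordered pair other than the pairs $(s_j^-,z_j^+)$. Before time $\ell+2$, a path from $s_j^-$ either ends at $o$ or moves forward through the layers, so it visits no other $s_{j'}^-$. Therefore the temporal $s_j^-$–$z_j^+$ paths are exactly the corresponding paths of $\mathcal N$. ∎

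The following fact will keep paths on their intended routes.

**Observation 3.** *Let $g,g_1,\dots,g_\lambda\in[G]$ and $P>\lambda G^2$. If $\sum_i g_i\equiv\lambda g$ and $\sum_i g_i^2\equiv\lambda g^2 \pmod P$, then every $g_i$ equals $g$.*

Indeed, both congruences are equalities of integers, and they give $\sum_i(g_i-g)^2=0$.

## 3 Limiting Reachability

In this section we prove the following.

**Theorem 4.** *There is an $\varepsilon>0$ such that, unless FPT = W[1], none of the following problems has a polynomial-time $N^\varepsilon$-approximation, where $N$ is the number of vertices: MinMaxReachDelete, MinMaxReachDelay for any fixed $\delta\geq1$, and Directed Multicut on acyclic digraphs.*

The proof has three steps.

**Step 1 (creating the gap):** We turn a Clique instance into a monotone formula. The gap is a power of the formula size, with an exponent independent of $k$.

**Step 2 (read-once formulas):** We replace the formula by a family of formulas, each of which uses every variable at most once.

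**Step 3 (the network):** We turn these formulas into series-parallel digraphs and lay them out along lines.

A *monotone formula* is built from variables by conjunctions and disjunctions of arbitrary fan-in. Its variables have positive integer weights. A set of variables *satisfies* the formula if setting exactly these variables to true does.

The idea of Step 1 is to encode the clique vertices as $k$ subsets of $[n]$, where $n$ is logarithmic in the size of the graph. Listing these subsets takes $kn$ bits. Up to a permutation $\pi$ of $[n]$, however, they are described by a short histogram. The formula ranges only over histograms and over pairs of $n$-bit vectors, which are meant to be $(x,\pi x)$. We show that a typical such pair already commits a light satisfying set to all $k$ vertices.

**Lemma 5.** *Given a graph $H$ with $h$ vertices and at least one edge, and $k\ge2$, one can compute in time $f(k)h^{O(1)}$ integers $L\ge 4$ and $w$ and a monotone formula $\Phi$ of depth at most six such that:*

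1. *The number of leaves and the total weight of the variables are at most $L^{384}$.*
2. *If $H$ has a $k$-clique, then a set of weight $w$ satisfies $\Phi$.*
3. *If a set of weight at most $Lw$ satisfies $\Phi$, then $H$ has a $k$-clique.*

*Moreover, $L\le f(k)h^{O(1)}$, and $L$ can be made larger than any given constant.*

*Proof.* Let $n$ be the least multiple of $64$ that exceeds a constant of our choice and satisfies
$$n\ge16\ln h,\qquad (n+1)^{2^k}\le2^n,\qquad 2(k+1)\le2^{n/64}.$$
Put $L=2^{n/64}$ and $w=(k+1)2^n$.

By Hoeffding's inequality, a Hamming ball of radius $n/8$ in $\{0,1\}^{n/2}$ has density at most $e^{-n/16}$. So we can greedily pick $h$ words with pairwise distance at least $n/8$. Append to each word its complement. This gives sets $C_\alpha\subseteq[n]$, for $\alpha\in V(H)$, with
$$|C_\alpha|=n/2,\qquad |C_\alpha\cup C_\beta|\ge5n/8\quad(\alpha\ne\beta).\tag{1}$$

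Call a tuple $T=(T_1,\dots,T_k)$ of $n/2$-element subsets of $[n]$ *sorted* if the $k$-bit membership vectors of $1,\dots,n$ are lexicographically nondecreasing. Such a tuple is determined by how often each membership vector occurs. Hence there are at most $(n+1)^{2^k}\le2^n$ sorted tuples.

We use variables $A[x,y]$ of weight $1$ for $x,y\in\mathbb F_2^n$. We also use variables $Q[i,\alpha,\xi,\zeta]$ of weight $2^{n/2}$ for $i\in[k]$, $\alpha\in V(H)$, and $\xi,\zeta\in\mathbb F_2^{n/2}$. Define
$$\Phi=\bigvee_{T\text{ sorted}}\ \bigwedge_{a,b\in\mathbb F_2^n}\ \bigvee_{x,y\in\mathbb F_2^n}\Big(A[a,y+b]\wedge A[x+a,b]\wedge\bigwedge_{i<j}\Psi_{ij}(T,x,y)\Big),$$
where
$$\Psi_{ij}(T,x,y)=\bigvee_{(\alpha,\beta):\,\{\alpha,\beta\}\in E(H)}\Big(Q[i,\alpha,x|_{T_i},y|_{C_\alpha}]\wedge Q[j,\beta,x|_{T_j},y|_{C_\beta}]\Big).$$
There are at most $2^{5n}(2+k^2h^2)\le2^{6n}=L^{384}$ leaves, and the total weight is at most $2^{3n}$. The construction takes time $2^{O(n)}\le f(k)h^{O(1)}$.

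**Statement 2.** Let $\alpha_1,\dots,\alpha_k$ form a clique. Sorting gives a sorted tuple $T$ and a permutation $\pi$ of $[n]$ with $\pi(T_i)=C_{\alpha_i}$ for all $i$. Let $\pi$ act on vectors by $(\pi x)_{\pi(v)}=x_v$. For all $x$ and $i$, take the variables
$$A[x,\pi x]\qquad\text{and}\qquad Q[i,\alpha_i,x|_{T_i},(\pi x)|_{C_{\alpha_i}}].$$
Since $x|_{T_i}$ determines $(\pi x)|_{C_{\alpha_i}}$, there are $2^{n/2}$ variables of the second kind for each $i$. The total weight is thus $w$. For given $a,b$, the choice $x=a+\pi^{-1}b$ and $y=\pi x$ satisfies the inner conjunction.

**Statement 3.** Put $M=(k+1)L\le2^{n/32}/2$, and let $S$ be a satisfying set of weight at most $Lw=M2^n$. It contains at most $M2^n$ variables $A[\cdot]$ and at most $M2^{n/2}$ variables $Q[\cdot]$. Fix a tuple $T$ whose subformula is true. For each $(a,b)$, fix a pair $(x,y)$ whose conjunction is true. Choosing $(a,b)$ uniformly makes $x$ and $y$ random variables.

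We can recover $(a,b)$ from $x$ and the variable $A[x+a,b]\in S$. We can also recover it from $y$ and $A[a,y+b]\in S$. So for every $X\subseteq\mathbb F_2^n$,
$$\Pr[x\in X]\le M|X|/2^n\qquad\text{and}\qquad\Pr[y\in X]\le M|X|/2^n.\tag{2}$$

Call $(i,\xi)$ *crowded* if $S$ contains more than $4M^2$ variables of the form $Q[i,\cdot,\xi,\cdot]$. There are at most $2^{n/2}/(4M)$ crowded pairs. Thus the vectors $x$ for which some $(i,x|_{T_i})$ is crowded have density at most $1/(4M)$. By (2), our random $x$ is such a vector with probability at most $1/4$.

Call a vector $y$ *ambiguous* if there are an uncrowded pair $(i,\xi)$ and vertices $\alpha\ne\beta$ with
$$Q[i,\alpha,\xi,y|_{C_\alpha}]\in S\qquad\text{and}\qquad Q[i,\beta,\xi,y|_{C_\beta}]\in S.$$
At most $M2^{n/2}\cdot4M^2$ pairs of variables can occur here. By (1), each pair fixes at least $5n/8$ coordinates of $y$. So the ambiguous vectors have density at most $4M^32^{-n/8}$. By (2), our random $y$ is ambiguous with probability at most $4M^42^{-n/8}\le1/4$.

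Choose an outcome in which neither event occurs. For each $i$ there is then at most one vertex $\alpha_i$ with $Q[i,\alpha_i,x|_{T_i},y|_{C_{\alpha_i}}]\in S$. Every $\Psi_{ij}(T,x,y)$ is true, so these vertices exist and are pairwise adjacent. ∎

A formula is *read-once* if no variable labels two of its leaves. Let $m$ be the number of leaves of $\Phi$, and put
$$t=770,\qquad w'=tmw,\qquad L'=\sqrt L/t.$$

**Lemma 6.** *One can compute in time $L^{O(1)}$ read-once monotone formulas $\Phi_1,\dots,\Phi_G$ on a common set of weighted variables, each with $tm$ leaves and depth at most seven, such that:*

1. *If $H$ has a $k$-clique, then one set of weight $w'$ satisfies all $\Phi_g$.*
2. *Otherwise, every set of weight at most $L'w'$ satisfies at most $G/4$ of them.*

*Proof.* Replace each variable $u$ by copies $(u,i,j)$, for $i\in[t]$ and $j\in\mathbb Z_m$, each with the weight of $u$. Number the leaves of $\Phi$ by $\mathbb Z_m$. For every $\sigma\in\mathbb Z_m^t$, form a formula by replacing each leaf $\lambda$, labeled $u$, with
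$$\bigwedge_{i\in[t]}(u,i,\lambda+\sigma_i).$$
These $G=m^t$ formulas are read-once. Taking all copies of a satisfying set proves Statement 1.

For Statement 2, put $\eta=L^{-1/2}$ and let $S$ have weight at most $L'w'=\eta mLw$. Call $u$ *heavy* if, for some $i$, the set $S$ contains at least $\eta m$ of the copies $(u,i,\cdot)$. The heavy variables have total weight at most $Lw$, so they do not satisfy $\Phi$. If $S$ satisfies the formula for $\sigma$, it must therefore satisfy the replacement of some leaf whose variable is not heavy. For uniform $\sigma$ this has probability at most $m\eta^t\le1/L\le1/4$. ∎

**Lemma 7.** *One can compute in time $L^{O(1)}$ an integer $Z$ and a network $\mathcal N$ of size $L^{O(1)}$ with finite $\operatorname{cut}(\mathcal N)$ such that $\operatorname{cut}(\mathcal N)\le Zw'$ if $H$ has a $k$-clique, and $\operatorname{cut}(\mathcal N)>L'Zw'/4$ otherwise.*

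*Proof.* Turn each $\Phi_g$ into an acyclic digraph $B_g$ with one source and one sink. A leaf becomes an arc labeled by its variable, a disjunction becomes a series composition, and a conjunction becomes a parallel composition. By induction, a set satisfies $\Phi_g$ if and only if it contains a label of every source–sink path of $B_g$.

Put
$$\mu=tm,\quad \Lambda=2\mu^7,\quad P=\Lambda G^2+1,\quad Y=\mathbb Z_P^2,\quad d_g=(g,g^2)\in Y.$$
A *site* is a pair $(i,y)\in[\Lambda]\times Y$, and $Z$ is the number of sites. For each site $(i,y)$ and variable $u$, create a priced vertex $(i,y,u)$ with the weight of $u$. Create an unpriced *hub* $(i,y,g,v)$ for all $0\le i\le\Lambda$, $y\in Y$, $g\in[G]$, and $v\in V(B_g)$. For every site $(i,y)$ and every $g$, add the following paths.

- For each vertex $v$ of $B_g$, add a *waiting path* from $(i-1,y-d_g,g,v)$ to $(i,y,g,v)$ through a new unpriced vertex.
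- For each arc $(v,v')$ of $B_g$, labeled $u$, add $(i-1,y-d_g,g,v)\to(i,y,u)\to(i,y,g,v')$.

For all $y$ and $g$, the hubs $(0,y,g,\text{source})$ and $(\Lambda,y+\Lambda d_g,g,\text{sink})$ form a pair. Its *line* consists of the sites $(i,y+id_g)$, ordered by $i\in[\Lambda]$. Waiting paths alone join no pair, so $\operatorname{cut}(\mathcal N)$ is finite.

Suppose that $S$ has weight $w'$ and satisfies all formulas. Remove $(i,y,u)$ for all sites and all $u\in S$. Consider a path joining a pair with index $g$. Leaving a hub with index $g'$ changes the $Y$-coordinate by $d_{g'}$, and the total change is $\Lambda d_g$. By Observation 3, all hubs on the path have index $g$. As $\Phi_g$ is read-once, each passage through a priced vertex follows a single arc of $B_g$. The path thus traces a source–sink path of $B_g$, and so it meets a removed vertex.

Now suppose that $H$ has no $k$-clique, and remove priced vertices of weight at most $L'Zw'/4$. Call a formula *false at a site* if the variables removed at that site do not satisfy it. At most a quarter of the sites lose weight more than $L'w'$. By Lemma 6, a uniformly random $\Phi_g$ is therefore false at a uniformly random site with probability at least $1/2$. For each $g$, the lines with index $g$ partition the sites. Hence there is a line, with some index $g$, that contains $\mu^7$ sites at which $\Phi_g$ is false.

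We claim the following. If a subformula of depth at most $d$ is false at $\mu^d$ sites of this line, then its digraph has a source–sink path whose arcs can be assigned, in strictly increasing order, to some of these sites, so that no arc's label is removed at its site.

We use induction on $d$. The claim is clear for a leaf. For a disjunction, every child is false at all the given sites. We give the at most $\mu$ children consecutive groups of $\mu^{d-1}$ sites and concatenate their paths. For a conjunction, some child is false at $\mu^{d-1}$ of the sites, and we use its path.

Apply the claim to $\Phi_g$, and use waiting paths at the unassigned sites. This joins the pair belonging to the line. ∎

*Proof of Theorem 4.* Apply Lemmas 5, 6, and 7, followed by Lemma 1 or by vertex splitting. The resulting instance has $N\le L^c$ vertices for an absolute constant $c$. The optima in the two cases differ by a factor of more than $\sqrt L/(4t)$. For large $L$ this exceeds $L^{1/3}\ge N^{1/(3c)}$. A polynomial-time $N^{1/(3c)}$-approximation would thus decide Clique in time $f'(k)h^{O(1)}$ for a computable $f'$. ∎

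## 4 Preserving Reachability

For connecting pairs, we obtain the same kind of bound from P ≠ NP.

**Theorem 8.** *There is an $\varepsilon>0$ such that Minimum Temporal Connectivity, and Directed Steiner Forest on acyclic digraphs, are NP-hard to approximate within $N^\varepsilon$, where $N$ is the number of vertices.*

We use an auxiliary problem. A *labeled instance* is a layered digraph with pairs, as in a network, in which every arc has a label. The arcs between two consecutive layers form a *step*. A label may occur on many arcs, but only within one step. A set of labels is *feasible* if every pair is joined by a path that uses only labels from the set.

**Step 1 (creating the gap):** Paths compute the partial sums of a candidate exact cover, evaluated at two points of a finite field. Labels record one evaluation at a time.

**Step 2 (removing the labels):** We replace each label by many priced vertices, so that a path through one of them cannot switch to another arc with the same label.

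**Lemma 9.** *Given an Exact Cover instance with at most $n$ sets and at most $n$ elements, one can compute in time $n^{O(1)}$ a labeled instance and an integer $w$ such that:*

1. *If there is an exact cover, then some feasible set has size $w$.*
2. *Otherwise, every feasible set has size greater than $nw/2$.*

*Proof.* Add empty sets so that there are exactly $n$ sets. Choose a prime $p$ with $128n^9<p\le256n^9$ and put $w=2np$. Use the incidence vectors of the sets as the coefficients of polynomials $a_1,\dots,a_n\in\mathbb F_p[X]$ of degree less than $n$. Define $b$ in the same way from the whole universe. Since $p>n$, exact covers correspond to the solutions $x\in\{0,1\}^n$ of $\sum_i x_ia_i=b$.

For every $(s,s')\in\mathbb F_p^2$, create a separate digraph with vertices $(i,v,v')$, where $0\le i\le n$ and $v,v'\in\mathbb F_p$. For all $i\in[n]$, $v,v'\in\mathbb F_p$, and $x_i\in\{0,1\}$, add a path of length two
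$$\text{from }\big(i-1,\ v-x_ia_i(s),\ v'-x_ia_i(s')\big)\text{ to }(i,v,v').$$
Label its arcs $(i,1,s,v)$ and $(i,2,s',v')$. The pair of this digraph is $\big((0,0,0),(n,b(s),b(s'))\big)$. The instance is the disjoint union of these digraphs, which share their labels.

**Statement 1.** Given a solution $x$, put $f_i=\sum_{j\le i}x_ja_j$. The $2np$ labels $(i,1,s,f_i(s))$ and $(i,2,s,f_i(s))$ form a feasible set.

**Statement 2.** Suppose that there is no exact cover, but that some feasible set $S$ has size at most $nw/2=n^2p$. Let $A$ be the set of triples $(i,s,v)$ with $(i,1,s,v)\in S$ or $(i,2,s,v)\in S$. Discard the triples $(n,s,v)$ with $v\ne b(s)$, since no path joining a pair uses them.

A polynomial $f$ of degree less than $n$ is *popular at level* $i\in[n]$ if $(i,s,f(s))\in A$ for at least $p/(8n^3)$ values of $s$. At level $0$, we declare only the zero polynomial popular.

Distinct polynomials agree in fewer than $n$ points. In particular, only $b$ can be popular at level $n$. Also, every level has fewer than $16n^5$ popular polynomials, because otherwise inclusion–exclusion gives
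$$|A|\ge16n^5\cdot\frac p{8n^3}-\binom{16n^5}{2}n\ge2n^2p-128n^{11}>n^2p.$$

Call $(i,f)$ an *exit* if $f$ is not popular at level $i$, but $f$ or $f-a_i$ is popular at level $i-1$. There are at most $32n^6$ exits. An exit *serves* $(s,s')$ if both $(i,s,f(s))$ and $(i,s',f(s'))$ lie in $A$. As $f$ is not popular, the exit serves fewer than $p^2/(64n^6)$ pairs. So some $(s,s')$ is served by no exit.

Take a path that joins the pair of the digraph for $(s,s')$ and uses only labels from $S$. It determines bits $x_1,\dots,x_n$ with partial sums $f_0=0,f_1,\dots,f_n$. Both $(i,s,f_i(s))$ and $(i,s',f_i(s'))$ lie in $A$ for all $i\in[n]$. There is no exact cover, so $f_n\ne b$ and $f_n$ is not popular at level $n$. Let $i$ be the first level at which $f_i$ is not popular. Then $(i,f_i)$ is an exit serving $(s,s')$, a contradiction. ∎

Minimum Label Path asks for a path between two given vertices that uses as few distinct labels as possible. Composing the $p^2$ digraphs in series gives an instance of it. Feasibility of a label set is also computed, layer by layer, by a monotone circuit of polynomial size. This yields the following.

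**Corollary 10.** *For some $\varepsilon>0$, directed Minimum Label Path and Minimum Monotone Satisfying Assignment for circuits are NP-hard to approximate within the $\varepsilon$-th power of the input size.*

We now carry out Step 2.

**Lemma 11.** *Fix a positive integer $c$ and put $t=2c+2$. Given $L\ge4$ and a labeled instance with at most $L^c$ vertices, arcs, and pairs, one can compute in time $L^{O(1)}$ a network $\mathcal N$ and an integer $Z$ such that, for every $w>0$:*

1. *If a feasible set of size at most $w$ exists, then $\operatorname{con}(\mathcal N)\le tZw$.*
2. *If $\operatorname{con}(\mathcal N)\le\sqrt L\,Zw/4$, then a feasible set of size at most $Lw$ exists.*

*Proof.* Let the instance have $m$ arcs and $\ell$ steps. Choose a prime $J$ between $16t^2m^2$ and $32t^2m^2$. Subdivide each arc $e$, labeled $u$, into $t$ consecutive *pieces* $e_1,\dots,e_t$ with new labels $u_1,\dots,u_t$. Identify the $tm$ pieces with distinct elements of $\mathbb Z_J$.

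Put $P=2\ell J^4+1$, $Y=(\mathbb Z_P^4)^t$, and $Z=|Y|J$. A *direction* is a pair $\sigma=(a,b)\in[J^2]^2$. For $\kappa\in[t]$, let $d_\kappa(\sigma)\in Y$ be $(a,a^2,b,b^2)$ in block $\kappa$ and zero in the other blocks. Fix a bijection $a\mapsto\bar a$ from $[J^2]$ to $\mathbb Z_J^2$, and put $\psi(\sigma)=\langle\bar a,\bar b\rangle\in\mathbb Z_J$.

The network has an unpriced vertex $(v,y)$ for each vertex $v$ of the subdivided digraph and each $y\in Y$. It has a priced vertex $(u_\kappa,y,j)$ of weight $1$ for each new label $u_\kappa$, each $y\in Y$, and each $j\in\mathbb Z_J$. For every piece $e_\kappa=(v,v')$ labeled $u_\kappa$, every $y$, and every direction $\sigma$, add the arcs
$$(v,y)\to\big(u_\kappa,\ y+d_\kappa(\sigma),\ e_\kappa+\psi(\sigma)\big)\to\big(v',\ y+2d_\kappa(\sigma)\big).$$
A *line* is a tuple $(y,\sigma_1,\dots,\sigma_t)$ consisting of an element of $Y$ and $t$ directions. Write $D=\sum_\kappa d_\kappa(\sigma_\kappa)$. For every line and every original pair $(s,z)$, the network has the pair $\big((s,y),(z,y+2\ell D)\big)$.

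Statement 1 follows by taking all priced vertices that stem from a feasible set of labels.

For Statement 2, let $S$ be a set of at most $\sqrt L\,Zw/4$ priced vertices that connects all pairs. We first describe the paths that join a pair. We then extract a feasible set from a random line.

*Paths follow their lines.* Fix a line and put
$$y_{i,\kappa}=y+2(i-1)D+2\sum_{\kappa'<\kappa}d_{\kappa'}(\sigma_{\kappa'}),\qquad y^*_{i,\kappa}=y_{i,\kappa}+d_\kappa(\sigma_\kappa).$$
A path joining a pair of this line makes $2\ell$ moves in block $\kappa$, and they sum to $2\ell d_\kappa(\sigma_\kappa)$. By Observation 3, applied to each of the two entries of a direction, all these moves have direction $\sigma_\kappa$. In particular, the path enters and leaves each priced vertex with the same direction. The last coordinate of that vertex then forces both arcs to belong to the same piece.

The path therefore traces a path joining the original pair. Each traced arc $e$, with label $u$ in step $i$, is *open*, meaning that
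$$\big(u_\kappa,\ y^*_{i,\kappa},\ e_\kappa+\psi(\sigma_\kappa)\big)\in S\quad\text{for all }\kappa\in[t].\tag{3}$$

*Few labels are heavy.* Put $\eta=L^{-1/2}$. Let $\rho(u_\kappa,y)$ be the density of $\{j:(u_\kappa,y,j)\in S\}$ in $\mathbb Z_J$. At most $|S|/(\eta J)\le Lw|Y|/4$ pairs $(u_\kappa,y)$ have $\rho(u_\kappa,y)\ge\eta$. Call an original label $u$ of step $i$ *heavy* on a line if $\rho(u_\kappa,y^*_{i,\kappa})\ge\eta$ for some $\kappa$.

On a uniformly random line, each $y^*_{i,\kappa}$ is uniform. The expected number of heavy labels is thus at most $Lw/4$. With probability at least $3/4$, there are at most $Lw$ of them.

*Arcs with other labels are rarely open.* Fix an arc $e$ with label $u$ in step $i$. We claim that
$$\Pr[e\text{ is open and }u\text{ is not heavy}]\le\eta^t+tJ^{-1/2}.\tag{4}$$
For $\kappa\in[t]$, define
$$f_\kappa(y,j)=\mathbf 1[\rho(u_\kappa,y)<\eta]\cdot\big(\mathbf 1[(u_\kappa,y,j)\in S]-\rho(u_\kappa,y)\big),$$
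$$F_\kappa(y)=\mathbb E_\sigma\, f_\kappa\big(y+d_\kappa(\sigma),\ e_\kappa+\psi(\sigma)\big).$$
Let $\omega$ be a primitive complex $J$-th root of unity. Expand $f_\kappa$ in the characters $\chi(y)\omega^{\beta j}$ of $Y\times\mathbb Z_J$, using the uniform probability measure. Since $f_\kappa(y,\cdot)$ has mean zero for every $y$, the coefficients with $\beta=0$ vanish. Hence
$$\widehat F_\kappa(\chi)=\sum_{\beta\ne0}\widehat f_\kappa(\chi,\beta)\,\omega^{\beta e_\kappa}\;\mathbb E_{a,b}\Big[\chi\big(d_\kappa(a,b)\big)\,\omega^{\beta\langle\bar a,\bar b\rangle}\Big].$$
The factor $\chi(d_\kappa(a,b))$ is a function of $a$ times a function of $b$, both of modulus one. For $\beta\ne0$, the $J^2\times J^2$ matrix $(\omega^{\beta\langle\bar a,\bar b\rangle})$ has orthogonal rows of Euclidean length $J$. So each expectation above has modulus at most $J\cdot J\cdot J/J^4=1/J$. Cauchy–Schwarz over $\beta$ and Parseval's identity give
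$$\|F_\kappa\|_2^2\le J\cdot J^{-2}\,\|f_\kappa\|_2^2\le1/J.$$

Let $\mathcal E_\kappa$ be the event that, for all $\kappa'\le\kappa$, the vertex in (3) with index $\kappa'$ lies in $S$ and $\rho(u_{\kappa'},y^*_{i,\kappa'})<\eta$. The point $y_{i,1}$ is uniform and independent of the directions. Both $\mathcal E_{\kappa-1}$ and $y_{i,\kappa}$ are determined by $y_{i,1},\sigma_1,\dots,\sigma_{\kappa-1}$, so they are jointly independent of $\sigma_\kappa$. The indicator of the $\kappa$-th condition is at most $\eta+f_\kappa(y^*_{i,\kappa},e_\kappa+\psi(\sigma_\kappa))$. As $y_{i,\kappa}$ is uniform,
$$\Pr[\mathcal E_\kappa]\le\eta\Pr[\mathcal E_{\kappa-1}]+\mathbb E\,|F_\kappa(y_{i,\kappa})|\le\eta\Pr[\mathcal E_{\kappa-1}]+J^{-1/2}.$$
Induction on $\kappa$ proves (4).

By (4), the probability that some open arc has a label that is not heavy is at most
$$m\eta^t+mtJ^{-1/2}\le\tfrac14+\tfrac14.$$
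Hence there is a line with at most $Lw$ heavy labels on which every open arc has a heavy label. Every original pair is joined by a path of open arcs, so these labels form a feasible set. ∎

*Proof of Theorem 8.* Apply Lemma 9. If the set of all labels is not feasible, there is no exact cover, and we can detect this directly. Otherwise apply Lemma 11 with $L=n/2$ and a suitable absolute constant $c$, followed by Lemma 2 or by vertex splitting. The resulting instance has $N\le n^{c'}$ vertices for an absolute constant $c'$. The optima in the two cases differ by a factor of more than $\sqrt{n/2}/(4t)$, which exceeds $N^{1/(3c')}$ for large $n$. ∎

## 5 Conclusion

Under standard assumptions, neither limiting nor preserving temporal reachability admits a subpolynomial approximation ratio. The same holds for Directed Multicut and Directed Steiner Forest. For limiting reachability, a single instance gives the bound for both deleting and delaying, even when the delay is one time step.

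Three questions remain open. First, our exponents are very small, and the best achievable exponents are unknown. Second, we do not know whether Theorem 4 holds under P ≠ NP alone. Third, Theorem 4 bounds the reachable set of each vertex separately. It does not cover the problems of Molter et al. [22], which bound the set reached jointly by given sources. Minimizing the number of deletions in that setting generalizes Minimum $k$-Union, and our formulas do not appear to reduce to it.
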